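\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{{\bf R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Sg}{\mathcal{S}}
\renewcommand{\d}{\mathrm{d}}

\title[Ergodicity of Sinai billiards]{Is a Sinai billiard with non-algebraic scatterers ergodic?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the billiard flow outside finitely many disjoint strictly convex $C^3$ scatterers on a flat torus of any dimension. This is the standard model of the periodic Lorentz gas, and the same flow underlies broken ray tomography. We prove that it is ergodic, whether the horizon is finite or not. In dimensions three and higher, earlier proofs needed algebraic scatterers or a hypothesis on the complexity of the singularity sets. If the horizon is finite, we also show that measurable solutions of the transport equation are Lipschitz. It follows that the broken ray transform outside any finite number of strictly convex obstacles determines a $C^1$ function, and determines a tensor field up to the natural gauge. No assumption on trapped or tangent rays is made.
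\end{abstract}

\maketitle

\section{Introduction}
In the periodic Lorentz gas, or Sinai billiard, a point moves with unit speed on a flat torus of dimension $n\ge2$ and bounces elastically off finitely many disjoint strictly convex scatterers. Let $\phi^t$ be the resulting flow. The first question about it is ergodicity: is every measurable solution of
\begin{equation}\label{inv}
u\circ\phi^t=u
\end{equation}
constant? Sinai \cite{Sinai} proved this for $n=2$. The difficulty comes from the rays tangent to the scatterers, which cut the stable and the unstable manifolds into arbitrarily short pieces. The local ergodic theorem of Sinai and Chernov \cite{SC}, see also \cite{KSS,LW}, was designed to overcome this in all dimensions.

In 2002, B\'alint, Chernov, Sz\'asz and T\'oth \cite{BCST1,BCST2} discovered that for $n\ge3$ the singularity sets of the iterates of the billiard map lack the regularity used in those proofs. They repaired the theorem for scatterers with \emph{algebraic} boundaries. Bachurin, B\'alint and T\'oth \cite{BBT} later derived ergodicity from a growth property of the unstable manifolds. That property holds if the horizon is finite and the complexity of the singularity sets grows subexponentially \cite{BT1}, but the complexity can grow exponentially \cite{BT2}. To the best of our knowledge, ergodicity for general smooth scatterers has remained open for $n\ge3$; see \cite{Szasz} for a survey.

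A second open problem about the same flow comes from tomography. Place reflecting obstacles in $\R^n$, and integrate an unknown function $f$ over the broken rays which come from infinity and return there. Do these data determine $f$? Eskin \cite{Eskin} proved that they do for several planar obstacles with corners which prevent trapping. Ilmavirta and Salo \cite{IS} treated one smooth convex obstacle on a surface of non-positive curvature. Ilmavirta and Paternain \cite{IP} extended this to tensor fields and to all dimensions; see also \cite{JKR}. These two works exclude trapped rays and rays with two nearly tangential reflections. Both kinds are present as soon as there are two smooth convex obstacles, and that case is listed as open even in the plane \cite{Ilm,JR}. Without reflections, hyperbolic trapping was handled by Guillarmou \cite{Gui}, by methods which need a smooth flow.

We settle the first problem in Theorem~\ref{thm1}, and the second one, for strictly convex obstacles, in Theorem~\ref{thm3}. The link between them is Theorem~\ref{thm2}, a regularity theorem for the transport equation.

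One step of the proof, Proposition~\ref{p_escape}, parallels an argument in the work of Stefanov and Uhlmann on synthetic aperture radar \cite{SU}. They showed that a singularity which leaves no trace in the data must be accompanied by a mirror image of the same strength, then by the image of the latter, and so on along a billiard trajectory. This chain leaves every compact set. Therefore, a weak a priori restriction on the singularities excludes all of them.

Here the singularities are those of a solution of \eqref{inv}, or of its inhomogeneous version, and they are described by the singular part of its derivative. The a priori restriction is that this derivative is a locally finite measure. We deduce it from the classical estimate for the measure of the points with short invariant manifolds, which needs no regularity of the iterated singularity sets. Each reflection carries the singular part into itself, up to a factor of modulus one. Convex mirrors make the resulting chain of covectors unbounded, and the two facts are compatible only if the singular part is zero. Rays with several tangencies, the source of the difficulty in \cite{BCST1}, play no role: they form a countable union of sets of codimension two, which the derivative of a function of bounded variation does not charge.

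We also use several classical tools. These are the Hopf argument, Liv\v sic's version of it for measurable solutions \cite{Liv}, the counting of returns from the tail bound of Sinai and Chernov \cite{SC,KSS,LW}, and the energy identity with reflections of \cite{IS,IP}, applied to one spherical harmonic at a time as in \cite{GK,PSU,IP}.

\section{Main Results}
Let $n\ge2$. A \emph{scatterer} is a compact convex body in $\R^n$ whose boundary is of class $C^3$ and has a positive definite second fundamental form. Fix a lattice $\mathcal L$ and a non-empty $\mathcal L$-invariant family of pairwise disjoint scatterers, finite modulo $\mathcal L$. Let $Q\subset\R^n/\mathcal L$ be the complement of the scatterers, and set $SQ=Q\times S^{n-1}$. Let $\nu$ be the unit normal to $\partial Q$ pointing into $Q$, and let
\[
R_xv=v-2(v\cdot\nu(x))\nu(x),\qquad x\in\partial Q.
\]
A \emph{broken ray} moves straight with unit speed, and changes its velocity from $v$ to $R_xv$ when it meets $\partial Q$ at $x$. We call such a meeting a \emph{reflection} if it is transversal and a \emph{tangency} otherwise. This defines the flow $\phi^t$, which preserves $\d x\,\d v$. The \emph{horizon is finite} if every straight line meets the interior of some scatterer.

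\begin{theorem}\label{thm1}
The flow $\phi^t$ is ergodic with respect to $\d x\,\d v$.
\end{theorem}

There is no condition on the horizon here. In particular, the theorem covers a torus with a single scatterer.

Next, let $f$ be a real function on $\bar Q\times S^{n-1}$. We say that a real measurable function $u$ solves the transport equation if
\begin{equation}\label{tr}
u(z)-u(\phi^tz)=\int_0^tf(\phi^sz)\,\d s\quad\text{for all $t$, along almost every broken ray.}
\end{equation}
We do not assume that $u$ is integrable. Set $X=v\cdot\nabla_x$.

\begin{theorem}\label{thm2}
Let the horizon be finite, let $f\in C^1(\bar Q\times S^{n-1})$, and let $u$ be a measurable solution of \eqref{tr}. Then, after a change on a null set, $u$ is Lipschitz on $\bar Q\times S^{n-1}$ with constant at most $C_Q\|f\|_{C^1}$, and
\begin{equation}\label{bvp}
Xu=-f\quad\text{in $SQ$},\qquad u(x,v)=u(x,R_xv)\quad\text{for $x\in\partial Q$}.
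\end{equation}
\end{theorem}

For a finite horizon, Theorem~\ref{thm1} is the case $f=0$. Note that $u$ is more regular than the flow, whose derivative is unbounded near the tangent rays.

We turn to tomography. Let $\Omega\subset\R^n$ be the complement of finitely many pairwise disjoint scatterers. We identify a symmetric tensor field of order $m\ge0$ with a function $f(x,v)$ which is a homogeneous polynomial of degree $m$ in $v$. If $f$ has bounded support, its broken ray transform is
\[
If(\gamma)=\int_{\R}f(\gamma(t),\dot\gamma(t))\,\d t,
\]
where $\gamma$ runs over the broken rays in $\bar\Omega$ with finitely many reflections and no tangencies.

\begin{theorem}\label{thm3}
Let $f$ be a symmetric tensor field of order $m$, of class $C^1(\bar\Omega)$ and with bounded support. If $m=0$, then $If=0$ implies $f=0$. If $m\ge1$, then $If=0$ if and only if $f=Xh$, where $h$ is a Lipschitz symmetric tensor field of order $m-1$ with bounded support such that $h(x,v)=h(x,R_xv)$ on $\partial\Omega$.
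\end{theorem}

The support of $f$ may reach the obstacles, and the obstacles may shadow each other in any way. For functions, the problem is often posed in a bounded convex domain containing the obstacles. That version follows from ours: by Helgason's support theorem \cite{Hel}, $If=0$ implies that $f$ vanishes outside the convex hull of the obstacles, so its extension by zero is $C^1$. Example~\ref{ex1} below shows that convexity alone is not enough.

\section{Proofs}

\subsection{Jacobi fields and tangent rays}
Let $d_0>0$ be the least distance between two scatterers of the periodic family, and let $D$ be their largest diameter. Set
\[
\M=\{(x,v);\ x\in\partial Q,\ |v|=1,\ v\cdot\nu(x)>0\},\qquad U_\alpha=\{(x,v)\in\M;\ v\cdot\nu(x)\ge\alpha\}.
\]
The sets $U_\alpha$, $\alpha>0$, are compact. A point $z\in\M$ is determined by its scatterer and by its oriented line $\ell(z)$. This identifies $\M$ with a finite disjoint union of connected open subsets of the $(2n-2)$-dimensional symplectic manifold of oriented lines. The symplectic volume is $\d\mu=(v\cdot\nu)\,\d x\,\d v$.

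Linear motion on a torus is recurrent, so the ray issued from any $z\in\M$ has a next reflection. We call the segment up to that reflection the \emph{leg} of $z$, and denote by $Tz\in\M$ the outgoing vector there. Then $T$ is a bijection of $\M$ preserving $\mu$. Let $\Sg\subset\M$ be the closed set of those $z$ whose leg has a tangency. Away from $\Sg$, the map $T$ is a symplectic local diffeomorphism of class $C^2$. Denote by $t_k$ the time of the reflection $T^kz$, with $t_0=0$, and by $\alpha_k$ the value of $v\cdot\nu$ there. Then $t_{k+1}-t_k\ge d_0$. Let $\Sg^+$ and $\Sg^-$ be the sets of those $z$ whose ray has a tangency at some positive, respectively negative, time.

A tangent vector to $\M$ is a variation of the line, that is, a normal vector field $J(t)$ along the leg, affine in $t$. We continue it along the broken ray by the reflection rule below, ignoring the tangencies, and call the result a \emph{Jacobi field}. If the normal spaces of consecutive legs are identified by $R_x$, then $J$ is continuous and piecewise affine, and
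\begin{equation}\label{jac}
J'(t_k+)-J'(t_k-)=\Theta_kJ(t_k),\qquad \Theta_k=\Theta_k^*,\qquad c\,\alpha_k\le\Theta_k\le C/\alpha_k.
\end{equation}
This is the mirror equation, see \cite{SC,BCST2}. Explicitly, $\Theta_kJ\cdot J$ is $2\alpha_k$ times the second fundamental form, evaluated on the projection of $J$ along $v$ to the tangent plane. Away from $\Sg$, this rule describes $\d T$. The symplectic form is $\omega(J_1,J_2)=J_1\cdot J_2'-J_1'\cdot J_2$, which is independent of $t$. We use it to identify covectors with Jacobi fields as well. Since $J$ is affine on each leg, we have there
\begin{equation}\label{aff}
|J'|\le\frac2{d_0}\max_{\text{leg}}|J|.
\end{equation}

\begin{lemma}\label{l_conv}
Let $J\not\equiv0$ be a real or complex Jacobi field. Then $|J(t)|$ is convex, has at most one zero, and tends to infinity as $t\to+\infty$ or as $t\to-\infty$. If $|J|$ is non-increasing, then
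\begin{equation}\label{gain}
|J(t)|\ge\big(1+c\,\alpha_k(t_k-t)\big)|J(t_k)|,\qquad t\le t_k.
\end{equation}
\end{lemma}

\begin{proof}
The norm of an affine function is convex, and by \eqref{jac} the derivative of $|J|$ jumps up by at least $c\,\alpha_k|J(t_k)|$ at $t_k$. This gives convexity and \eqref{gain}. It also shows that $|J|$ is not constant, so it tends to infinity in at least one direction. Between two zeros $J$ would vanish identically, and then it would vanish everywhere.
\end{proof}

For a scatterer $O$ and a line $\ell$, let $s_O(\ell)$ be the minimum on $\ell$ of the signed distance to $\partial O$, taken negative inside $O$. The lines tangent to $O$ are the zeros of $s_O$. Near them $s_O$ is $C^1$, and at a line tangent at time $t_*$ we have $\d s_O(J)=J(t_*)\cdot\nu$.

\begin{lemma}\label{l_sing}
There are countably many $C^1$ hypersurfaces in $\M$ with the following property. Each $z\in\Sg^\pm$ lies on one of them whose conormal at $z$ is a Jacobi field vanishing at some time $t_*$ with $\pm t_*>0$. The set $\Sg^+\cap\Sg^-$ lies in a countable union of $C^1$ submanifolds of codimension two.
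\end{lemma}

\begin{proof}
Let the first tangency of $z\in\Sg^+$ occur on the leg of $T^kz$, at the scatterer $O$. Then $T^k$ is a local diffeomorphism at $z$, and $z$ lies on the hypersurface $s_O\circ\ell\circ T^k=0$. Its conormal is the field with $J(t_*)=0$, $J'(t_*)=\nu$. The set $\Sg^-$ is treated in the same way. At a point of $\Sg^+\cap\Sg^-$ the two conormals are independent, since a non-zero Jacobi field cannot vanish twice.
\end{proof}

For the same reason, the lines tangent to two given scatterers form a submanifold of codimension two.

We need to measure how far a leg is from being tangent. Lift the leg of $z$ to $\R^n$, and let $\varrho(z)$ be the minimum of $1$ and of the numbers $|s_O(\ell(z))|$, over all scatterers $O$ within distance $D+1$ of the leg. Define the \emph{length} of a path $z(s)$ in $\M\setminus\Sg$ as $\int\max_{\text{leg}}|J_s|\,\d s$, where $J_s=\partial_sz$.

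\begin{lemma}\label{l_margin}
We have $\mu\{\varrho<\eps\}\le C\eps$. There is $c_0>0$ so that any path in $\M\setminus\Sg$ which starts at $z$ and has length less than $c_0\varrho(z)$ stays in a compact subset of $\M\setminus\Sg$.
\end{lemma}

\begin{proof}
For each of the finitely many $O$ modulo $\mathcal L$, the lines with $|s_O|<\eps$ have measure $O(\eps)$. The legs on a given oriented line are disjoint and not shorter than $d_0$, so a bounded number of them come within $D+1$ of $O$. This proves the first statement.

Along a path in $\M\setminus\Sg$, all lifted legs join the same two scatterers, so they are within Hausdorff distance $D$ of each other. Only the scatterers in the definition of $\varrho(z)$ can therefore be met by them or by their limits. For such an $O$, the minimum defining $s_O$ is attained at a bounded distance from the leg. By \eqref{aff}, the affine extension of $J_s$ is bounded there by $C\max_{\text{leg}}|J_s|$. Hence $s_O$ changes by at most $C$ times the length of the path. If $c_0=1/(2C)$, all these $|s_O|$ stay above $\varrho(z)/2$.
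\end{proof}

\subsection{Stable and unstable graphs}
We use the following standard facts of hyperbolic theory. They are proved in \cite[Parts I, II]{KS}. For their application to billiards in any dimension, see \cite{SC,KSS,BCST1}; an infinite horizon is dealt with there by adding transparent walls. These facts do not involve the local ergodic theorem or the geometry of the iterated singularity sets.

\begin{proposition}\label{p_KS}
Up to a null set, $\M$ is a countable union of compact sets, called blocks, with the following properties. Each point $z$ of a block is the center of embedded $C^1$ discs $W^s(z)$, $W^u(z)$ of dimension $n-1$, which depend continuously on $z$ within the block, in the $C^1$ topology. Moreover,

{\rm(a)} $W^s(z)$ does not meet $\Sg^+$, and its tangent vectors satisfy $J(t)\to0$ as $t\to+\infty$;

{\rm(b)} the holonomy between two transversals along the discs $W^s$ of a block takes sets of positive measure to sets of positive measure;

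{\rm(c)} a null set meets $W^s(z)$ in a null subset of that disc, for almost every $z$; and if $A$ is measurable, then for almost every $z\in A$, each neighborhood of $z$ in $W^s(z)$ meets $A$ in a set of positive measure.

The same holds for $W^u$, with time reversed.
\end{proposition}

We call a Jacobi field \emph{stable} if it tends to zero as $t\to+\infty$, and \emph{unstable} if it does so as $t\to-\infty$. By Lemma~\ref{l_conv}, a non-zero stable field never vanishes and its norm is non-increasing. By \eqref{aff}, $\omega$ vanishes on pairs of stable fields. Hence a tangent space of $W^s$ has the form $J'=B^sJ$ at each time, with $B^s\le0$ symmetric. Similarly, we get $B^u\ge0$. On a leg, $J(t+s)=(1+sB)J(t)$ cannot vanish, so
\begin{equation}\label{slopes}
-\frac1{t_{k+1}-t}\le B^s(t)\le0\le B^u(t)\le\frac1{t-t_k},\qquad t_k<t<t_{k+1}.
\end{equation}
At a reflection, $B^u$ increases by $\Theta_k$.

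Fix $z_0=(x_0,v_0)\in\M$. Describe a nearby line by its intersection $y$ with the hyperplane $x_0+v_0^\perp$, and by the projection $\eta$ of its direction to $v_0^\perp$. These coordinates are symplectic, and $(\d y,\d\eta)=(J(0),J'(0+))$ at $z_0$. Take a small coordinate ball $V_1$ about $z_0$, a smaller concentric ball $V$, and $\alpha>0$ with $V_1\subset U_\alpha$. By \eqref{jac} and \eqref{slopes}, the stable and the unstable spaces over $V_1$ have bounded symmetric slopes $\d\eta/\d y$. For some $c_1>0$, the stable slopes are at most $c_1$, and the unstable ones are at least $2c_1$.

Let $z=(y_0,\eta_0)\in V$, and let $\delta\le\delta_0$, with $\delta_0$ small and fixed. A \emph{stable graph of radius $\delta$} at $z$ is a $C^1$ graph $\eta=g^s(y)$, $|y-y_0|<\delta$, through $z$, which avoids $\Sg^+$ and lies in $T^{-k}W^s(T^kz)$ for some $k\ge0$. Unstable graphs $\eta=g^u(y)$ are defined similarly. The difference $g^u-g^s$ is the gradient of a uniformly convex function. Therefore, with a constant $C_1$,
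\begin{equation}\label{cross}
\begin{split}
&\text{if $g^s$ and $g^u$ are defined for $|y-y_1|\le C_1|g^u(y_1)-g^s(y_1)|$,}\\
&\text{then their graphs meet over that ball, transversely.}
\end{split}
\end{equation}

\begin{lemma}\label{l_size}
All $z\in V$ outside a set of measure $C\delta$ have stable and unstable graphs of radius $\delta$.
\end{lemma}

\begin{proof}
We treat the stable graphs; for the unstable ones, follow the ray backward. By Poincar\'e recurrence, we may assume that $z$ returns infinitely often to the intersection of $U_\alpha$ and its own block. Let $k$ be a large return time. Near $z$, the set $T^{-k}W^s(T^kz)$ is a graph over $y$. We try to continue this graph along each radial segment of length $\delta$ from $y_0$, which gives a path $z(s)$.

As long as the continuation exists, the fields $J_s$ are stable and $|J_s(0)|\le2$. Thus each path $T^jz(s)$, $j\ge0$, has length at most $2\delta$. If $\delta_0$ is small, those of them which start in $U_\alpha$ stay in $U_{\alpha/2}$. Let $p_j$ be the number of $i\in\{1,\dots,j\}$ with $T^iz\in U_\alpha$. By \eqref{gain}, with $\Lambda=1+c\,\alpha d_0/2$,
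\begin{equation}\label{contr}
\text{the length of $T^jz(s)$ is at most $2\delta\Lambda^{-p_j}$.}
\end{equation}
If $k$ is large, $T^kz(s)$ therefore stays away from the edge of $W^s(T^kz)$. The only other obstruction to the continuation is that some $T^jz(s)$ leaves every compact subset of $\M\setminus\Sg$. By Lemma~\ref{l_margin}, this requires
\begin{equation}\label{bad}
\varrho(T^jz)\le C\delta\Lambda^{-p_j}\quad\text{for some $j\ge0$.}
\end{equation}

Fix $p$, and consider those $z$ for which \eqref{bad} holds with $p_j=p$. Then $z$ is determined by $\zeta=T^jz$: it is the $(p+1)$-st term of the sequence $\zeta,T^{-1}\zeta,\dots$ which belongs to $U_\alpha$. The map $\zeta\mapsto z$ is piecewise a power of $T$, so it does not increase the measure of sets. By Lemma~\ref{l_margin}, these $z$ have measure at most $C\delta\Lambda^{-p}$. It remains to sum over $p$.
\end{proof}

\subsection{An a priori bound on the singularities}
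Assume for the moment that the horizon is finite. Then the legs have bounded length, and there are $L$, $\alpha_*>0$ so that
\begin{equation}\label{hor}
\text{every broken ray of length $L$ has a reflection in $U_{\alpha_*}$.}
\end{equation}
Otherwise, a limit of longer and longer rays with smaller and smaller deflections would be a line missing the interiors of all scatterers. By \eqref{gain}, stable fields then decay at a uniform exponential rate.

Vary a broken ray without tangencies so that $\partial_sx(t)=J(t)$ and $\partial_sv(t)=J'(t)$. If $a<b$ are not times of reflection, then
\[
\partial_s\int_a^bf\,\d t=\int_a^b(\nabla_xf\cdot J+\nabla_vf\cdot J')\,\d t+\sum_{a<t_k<b}(\partial_st_k)\big(f(x_k,R_{x_k}v_k)-f(x_k,v_k)\big),
\]
where $(x_k,v_k)\in\M$ are the reflections. Here $|\partial_st_k|\le|J(t_k)|/\alpha_k$, while $|R_{x_k}v_k-v_k|=2\alpha_k$, so the small factors $\alpha_k$ cancel. On any part of a leg, $\int|J'|\,\d t\le2\max|J|$. Summing over the legs, we get
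\begin{equation}\label{var}
\Big|\partial_s\int_a^bf\,\d t\Big|\le C\|f\|_{C^1}|J(a)|\qquad\text{for $J$ stable},
\end{equation}
with $C$ depending on $Q$ only. For $J$ unstable, the same holds with $|J(b)|$ on the right.

A solution $u$ of \eqref{tr} is continuous along almost every ray, so it defines a measurable function on $\M$. Since it may be unbounded, we work with $w=e^{iu}$. If $F(z)$ is the integral of $f$ over the leg of $z$, then $F\in C^1(\M\setminus\Sg)$, and
\begin{equation}\label{coc}
w=e^{iF}\,w\circ T\qquad\text{almost everywhere on $\M$.}
\end{equation}

\begin{proposition}\label{p_BV}
Assume that the horizon is finite or that $f=0$. There is a set $G\subset V$ of full measure so that if $z,z'\in G$, and a stable graph at $z$ meets an unstable graph at $z'$ in a point $z''$, then
\begin{equation}\label{hopf}
|w(z)-w(z')|\le C\|f\|_{C^1}\big(|z-z''|+|z'-z''|\big).
\end{equation}
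Moreover, $w$ has locally bounded variation on $\M$.
\end{proposition}

\begin{proof}
By Lusin's theorem, there are increasing compact sets $K_i\subset\M$, with union of full measure, on each of which $w$ is continuous. By Birkhoff's theorem, for almost every point the forward and the backward frequencies of visits to $K_i$ tend to one as $i\to\infty$. Let $G_0$ be an invariant set of full measure of such points, on which \eqref{coc} and the recurrence used in Lemma~\ref{l_size} hold.

Let $z,z_1\in G_0$, with $z_1$ on a stable graph at $z$. Join them by a radial path in the graph. By \eqref{contr}, the lengths of its images under $T^k$ tend to zero. For $i$ large, both points visit $K_i$ with frequency greater than $1/2$. Thus they do so simultaneously for infinitely many $k$, and $w(T^kz)-w(T^kz_1)\to0$ along those $k$. Iterate \eqref{coc}, and integrate \eqref{var} over the path. The endpoints of the rays move on $\partial Q$, which adds terms bounded by $\|f\|_{C^0}|J|/(v\cdot\nu)$ at the two ends. The first end is in $U_\alpha$, and the contribution of the second one tends to zero. This gives
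\begin{equation}\label{leaf}
|w(z)-w(z_1)|\le C\|f\|_{C^1}|z-z_1|.
\end{equation}
When $f=0$, estimate \eqref{var} is not needed. The same argument applies to unstable graphs.

Let $G$ consist of those $z\in G_0\cap V$ with the following two properties. First, for every $k$, almost every point of $W^u(T^{-k}z)$ is in $G_0$. Second, whenever $T^kz$ lies in a block $K$, each neighborhood of $z$ in $W^u(z)$ meets $G_0\cap T^{-k}K$ in a set of positive measure. By Proposition~\ref{p_KS}(c), $G$ has full measure.

Take $z,z',z''$ as in the statement. Let the stable graph lie in $T^{-k}W^s(T^kz)$, and let $K$ be the block of $T^kz$. The points $z_1\in W^u(z)\cap G_0\cap T^{-k}K$ close to $z$ have stable graphs $C^1$ close to the given one on any smaller ball. These graphs cross the unstable graph at $z'$ near $z''$, and by Proposition~\ref{p_KS}(b) they do so in a set of positive measure. We can therefore choose $z_1$ so that the crossing point $z_2$ is in $G_0$. Apply \eqref{leaf} to the pairs $(z,z_1)$, $(z_1,z_2)$ and $(z',z_2)$, and let $z_1\to z$. This proves \eqref{hopf}.

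Let $h$ be a small vector in the coordinates $(y,\eta)$. By \eqref{cross}, Lemma~\ref{l_size} and \eqref{hopf}, we have $|w(z+h)-w(z)|\le C|h|$ for all $z\in V\cap(V-h)$ outside a set of measure $C|h|$. Since $|w|=1$,
\[
\int_{V\cap(V-h)}|w(z+h)-w(z)|\,\d\mu\le C|h|.
\]
The difference quotients of $w$ are thus bounded in $L^1$, so its derivatives are finite measures on $V$.
\end{proof}

\subsection{Propagation of singularities}\label{sec_prop}
By Proposition~\ref{p_BV}, the derivative $Dw$, taken with respect to the volume $\mu$, is a Radon measure with values in the complexified cotangent bundle. Write its singular part as
\[
D^{\rm sing}w=J_z\,\sigma(\d z),\qquad \sigma\ge0,\qquad \|J_z\|^2:=|J_z(0)|^2+|J_z'(0+)|^2=1,
\]
where the covector $J_z$ is viewed as a complex Jacobi field. Each $\sigma(U_\alpha)$ is finite.

We use two general properties of functions of bounded variation, see \cite[Lemma~3.76, Theorem~3.77]{AFP}. The derivative does not charge sets which are null for the Hausdorff measure of codimension one, and its restriction to a $C^1$ hypersurface is conormal to that hypersurface. By Lemma~\ref{l_sing}, we get
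\begin{equation}\label{graze}
\begin{split}
&\sigma(\Sg^+\cap\Sg^-)=0,\\
&\text{for $\sigma$-almost every $z\in\Sg^\pm$, the field $J_z$ has a zero with $\pm t>0$.}
\end{split}
\end{equation}

Away from $\Sg$, the map $T$ is a local diffeomorphism preserving $\mu$ and $\omega$. Differentiate \eqref{coc} there. The term containing $\d F$ is absolutely continuous, so $D^{\rm sing}w=e^{iF}\,T^*D^{\rm sing}w$. Since $|e^{iF}|=1$, iteration gives
\begin{equation}\label{prop}
\sigma(T^kA)=\int_A\|\d T^kJ_z\|\,\sigma(\d z)
\end{equation}
for each integer $k$ and each Borel set $A$ whose rays have no tangency between the times $0$ and $t_k$. Thus a singularity at $(z,J)$ forces the whole chain of its mirror images $(T^kz,\d T^kJ)$ to be singular. This is our counterpart of the propagation theorem in \cite{SU}.

\begin{proposition}\label{p_escape}
If the horizon is finite, then $\sigma=0$, that is, $w\in W^{1,1}_{\rm loc}(\M)$.
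\end{proposition}

\begin{proof}
Let $U=U_\alpha$ with any $\alpha\le\alpha_*$. By \eqref{hor}, the first return map $T_U$ is a bijection of $U$. Splitting $A$ according to the return times, we see that \eqref{prop} holds for $T_U$ as well. Here $\d T_U^k$ stands for the differential of the corresponding power of $T$.

The set $A_0=U\setminus(\Sg^+\cup\Sg^-)$ is invariant under $T_U$. Hence, for all $k$,
\[
\int_{A_0}\big(\|\d T_U^kJ_z\|+\|\d T_U^{-k}J_z\|\big)\,\sigma(\d z)=2\sigma(A_0)<\infty.
\]
By Lemma~\ref{l_conv}, the integrand tends to infinity with $k$. Fatou's lemma gives $\sigma(A_0)=0$.

Next, let $A_1$ be the set of those $z\in U\setminus\Sg^+$ whose ray has a tangency between $T_U^{-1}z$ and $z$. The set $U\cap\Sg^-\setminus\Sg^+$ is the disjoint union of the sets $T_U^kA_1$, $k\ge0$. Therefore,
\[
\int_{A_1}\sum_{k\ge0}\|\d T_U^kJ_z\|\,\sigma(\d z)=\sigma(U\cap\Sg^-\setminus\Sg^+)<\infty.
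\]
By \eqref{graze}, $J_z$ has a zero at a negative time for $\sigma$-almost every $z\in A_1$. By convexity, $|J_z(t)|\to\infty$ as $t\to+\infty$, and the series diverges. Hence $\sigma(A_1)=0$, and both sides vanish. The set $U\cap\Sg^+\setminus\Sg^-$ is treated in the same way with time reversed, and $\Sg^+\cap\Sg^-$ is covered by \eqref{graze}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm2}}
Consider $w=e^{iu}$ on $SQ$. Let $Z\subset SQ$ be the set of those $(x,v)$ whose leg has tangencies on both sides of $x$. It is closed in $SQ$, and it lies in a countable union of submanifolds of codimension two. Near a point outside $Z$, the next or the previous reflection is a $C^2$ submersion into $\M$. By \eqref{tr} and Proposition~\ref{p_escape}, $w\in W^{1,1}_{\rm loc}(SQ\setminus Z)$.

We estimate the gradient. For almost every $z\in SQ$ and all integers $t>0$, we can differentiate the relation $w(z)=\exp\big(i\int_0^tf\big)\,w(\phi^tz)$. For a stable field $J$ along the ray issued from $z$ at time zero, \eqref{var} gives
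\[
|\d w_z(J(0),J'(0))|\le C\|f\|_{C^1}|J(0)|+|\d w_{\phi^tz}|\,\big(|J(t)|+|J'(t)|\big).
\]
By Poincar\'e recurrence, $|\d w_{\phi^tz}|$ is bounded along a sequence $t\to\infty$, so the last term can be dropped. Arguing similarly in the past, we get
\[
|\d w(a,B^sa)|+|\d w(a,B^ua)|\le C\|f\|_{C^1}|a|,\qquad a\perp v.
\]
After a reflection in $U_{\alpha_*}$ we have $B^u\ge c\,\alpha_*$. A free flight of duration $t$ adds $t$ to $(B^u)^{-1}$, and reflections increase $B^u$. By \eqref{hor}, $B^u-B^s\ge B^u\ge c>0$ uniformly. Subtracting the two directions above, we get $|\nabla_vw|\le C\|f\|_{C^1}$. By \eqref{slopes}, at each point one of $B^s$, $B^u$ has norm at most $2/d_0$. Hence the derivatives of $w$ in $x$ normal to $v$ satisfy the same bound. Finally, $|Xw|=|f|$.

In local coordinates, almost every line parallel to an axis misses $Z$. Thus the bound $|\nabla w|\le C\|f\|_{C^1}$ holds in the sense of distributions on all of $SQ$. Since $Q$ is connected and has a $C^1$ boundary, $w$ is Lipschitz with constant $C\|f\|_{C^1}$, where $C$ depends on $Q$ only.

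Apply this to $u/j$ and $f/j$, $j=1,2,\dots$. For $z,z'$ outside one null set,
\[
j\,\big|e^{iu(z)/j}-e^{iu(z')/j}\big|\le C\|f\|_{C^1}\dist(z,z').
\]
Letting $j\to\infty$, we see that $u$ is Lipschitz. Now \eqref{bvp} follows from \eqref{tr}. This proves Theorem~\ref{thm2}, and with it Theorem~\ref{thm1} for a finite horizon.

\subsection{Proof of Theorem~\ref{thm3}}
If $f=Xh$ with $h$ as in the theorem, then $h$ is continuous along broken rays, and $If=0$. For the converse, we may assume that $f$ is real.

We first move the problem to a torus. By a theorem of Henk and Zong \cite{HZ}, for each $\eps>0$ there is a periodic packing of $\R^n$ by unit balls so that the segments missing the concentric open balls of radius $\eps$ have bounded length. Take $\eps=1/4$ and use the small balls as scatterers. After a dilation and a translation, the gaps between them contain a closed ball $B$, disjoint from its lattice translates, whose interior contains $\supp f$ and the given obstacles. Add the given obstacles and their translates to the family. We get a table $Q$ with a finite horizon, on which we extend $f$ by zero.

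By ergodicity, almost every ray spends time outside $B$ arbitrarily far in the future and in the past. For $x\in B$, let $u(x,v)$ be the integral of $f$ over the ray up to its first exit from $B$. Set $u=0$ for $x\notin B$. Almost every complete passage through $B$ is a part of one of the rays in the definition of $I$, so the integral of $f$ over it is zero. Hence $u$ solves \eqref{tr}. By Theorem~\ref{thm2}, it is Lipschitz and satisfies \eqref{bvp}.

Expand $u=\sum u_k$ in spherical harmonics in $v$. Each $u_k$ is Lipschitz, vanishes outside $B$, and satisfies the boundary condition in \eqref{bvp}, because $R_x$ is orthogonal. Write $Xu_k=X_+u_k+X_-u_k$, where $X_\pm u_k$ has degree $k\pm1$, and set $\nabla^\perp=\nabla_x-vX$. We claim that in $L^2(SQ)$,
\begin{equation}\label{pestov}
(2k+n-3)\|X_-u_k\|^2+\|\nabla^\perp u_k\|^2\le(2k+n-1)\|X_+u_k\|^2.
\end{equation}
This is a form of the energy estimate of \cite{IP}. We include the proof, since our functions are only Lipschitz.

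Set $g=u_k$, and let $P=\nabla_vg$ be its gradient on the sphere. The divergence theorem for the field $v\,(P\cdot\nabla_xg)-P\,Xg$ gives
\begin{equation}\label{div}
\int_{SQ}\big(XP\cdot\nabla_xg-(\dive_xP)\,Xg\big)=-\int_{\partial Q\times S^{n-1}}Y\cdot\nabla_xg,\qquad Y=(v\cdot\nu)P-(P\cdot\nu)v.
\end{equation}
The vector $Y$ is tangent to $\partial Q$. To justify \eqref{div}, extend the finitely many coefficients of $g$ to Lipschitz functions on the torus and mollify them. Then the first derivatives converge in $L^2(SQ)$, the fields $Y$ converge uniformly, and the tangential derivatives on $\partial Q$ converge weakly.

On the boundary, $P(x,R_xv)=R_xP(x,v)$, so $Y$ is odd under $v\mapsto R_xv$. Differentiate $g(x,v)=g(x,R_xv)$ in $x$ in the direction $Y=Y(x,v)$. With $S=\d\nu>0$, we get
\[
Y\cdot\big(\nabla_xg(x,v)-\nabla_xg(x,R_xv)\big)=-2R_xP\cdot\big((v\cdot SY)\nu+(v\cdot\nu)SY\big)=-2\,Y\cdot SY.
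\]
Thus the right-hand side of \eqref{div} equals $\int Y\cdot SY\ge0$. On the left, use the identities
\begin{gather*}
XP=\nabla_vXg-\nabla^\perp g,\qquad \dive_v\nabla^\perp g=\dive_xP-(n-1)Xg,\\
\dive_xP=(k+n-2)X_-g-kX_+g.
\end{gather*}
For the last one, extend $g$ to a harmonic polynomial $\tilde g$ in $v$, homogeneous of degree $k$. Then $P=\partial_v\tilde g-kvg$ and $\partial_x\cdot\partial_v\tilde g=(2k+n-2)X_-g$. After an integration by parts in $v$, the left-hand side of \eqref{div} becomes
\[
-2\langle\dive_xP,Xg\rangle+(n-1)\|Xg\|^2-\|\nabla^\perp g\|^2.
\]
This is the right-hand side of \eqref{pestov} minus the left-hand side, and the claim is proved.

Set $a_k=\|X_+u_k\|^2$. Then $\sum a_k\le\|\nabla_xu\|^2<\infty$. For $k\ge m$, the equation $Xu=-f$ gives $X_+u_k+X_-u_{k+2}=0$. By \eqref{pestov} for $u_{k+2}$,
\[
(2k+n+1)\,a_k\le\big(2(k+2)+n+1\big)\,a_{k+2},\qquad k\ge m.
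\]
If one of these $a_k$ were positive, we would have $a_{k+2j}\ge c/j$, contradicting summability. Hence $X_+u_k=0$ for $k\ge m$. Now $X_-u_0=0$, and $2k+n-3>0$ for $k\ge1$. Therefore \eqref{pestov} implies $\nabla_xu_k=0$, and so $u_k=0$, for all $k\ge m$.

If $m=0$, this means that $u=0$ and $f=0$. If $m\ge1$, then
\[
h(x,v)=-\tfrac12\big(u(x,v)+(-1)^{m-1}u(x,-v)\big)
\]
is the restriction to $|v|=1$ of a tensor field of order $m-1$. It is supported in $B$, satisfies the boundary condition, and $Xh=f$. This proves the theorem.

\begin{example}\label{ex1}
The following obstruction, see \cite{IS}, shows what happens when the chain of mirror images stays bounded. Let two smooth convex obstacles in the plane have flat faces containing the bottom and the top side of the square $[0,1]^2$. Take $0\ne g\in C_0^\infty(0,1)$, and set
\[
f=g'(x_1),\qquad u=-g(x_1)/v_1
\]
in the square, and $f=u=0$ elsewhere. Reflections in the two faces preserve $v_1$, so \eqref{tr} holds and $If=0$. The solution is singular on the vertical rays, which are trapped. There $\Theta_k=0$, the conormal to $\{v_1=0\}$ is a constant Jacobi field, and Lemma~\ref{l_conv} fails.
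\end{example}

\section{The infinite horizon case: Completion of the proof of Theorem~\ref{thm1}}
Almost every line on the torus is dense, so almost every ray has reflections. It is therefore enough to show that $T$ is ergodic. Let $w=\pm1$ be a measurable $T$-invariant function. Proposition~\ref{p_BV} applies with $f=0$. The derivative of a two-valued function has no absolutely continuous part, so $Dw=J_z\,\sigma(\d z)$, and \eqref{graze} holds. What fails is \eqref{hor}: a chain of mirror images may leave all the sets $U_\alpha$ on which $\sigma$ is known to be finite. We show that the chain must nevertheless stay bounded.

\begin{proposition}\label{p_inf}
For $\sigma$-almost every $z\notin\Sg^+$, the function $|J_z(t)|$ is non-increasing. For $\sigma$-almost every $z\notin\Sg^-$, it is non-decreasing.
\end{proposition}

We need a refinement of Lemma~\ref{l_size}, which is a version of the tail bound of \cite{SC}. Denote by $N_\delta$ the set of those $z\in V$ which have no stable graph of radius $\delta$.

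\begin{lemma}\label{l_tail}
Let $A\subset V\setminus\Sg^+$ be compact, and let $\kappa>0$. Then $A$ has a neighborhood $V'$ so that $N_\delta\cap V'$ lies in a set of measure $\kappa\delta$ for all small $\delta$.
\end{lemma}

\begin{proof}
Let $H_\beta$ be the set of those $\zeta\in\M$ for which neither $\zeta$ nor $T^{-1}\zeta$ is in $U_\beta$. We show first that
\begin{equation}\label{two}
\lim_{\beta\to0}\ \limsup_{\eps\to0}\ \eps^{-1}\mu\big(H_\beta\cap\{\varrho<\eps\}\big)=0.
\end{equation}
Fix a scatterer $O$. Almost every line $\ell_0$ in the compact hypersurface $\{s_O=0\}$ is dense on the torus and is tangent to no other scatterer of the periodic family. Let $\ell$ be close to such an $\ell_0$, and consider a leg on $\ell$ within distance $D+1$ of $O$. It starts on one of finitely many scatterers, because $\ell_0$ meets the interiors of scatterers arbitrarily far back. If it does not start on $O$, then $v\cdot\nu$ is bounded below at its start. If it starts on $O$, then the previous leg lies on a line close to $\ell_0$ and does not start on $O$. Hence, for $\beta$ small, no such leg belongs to $H_\beta$, uniformly for $\ell$ near $\ell_0$. Cover a compact set of such $\ell_0$, of nearly full measure in $\{s_O=0\}$, by finitely many of these neighborhoods. The remaining lines with $|s_O|<\eps$ have measure at most a small multiple of $\eps$. Counting the legs as in Lemma~\ref{l_margin}, we get \eqref{two}.

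Given a large integer $K$, choose $V'$ so that the first $K$ legs have no tangency on a compact neighborhood of $\bar V'$. For $z\in V'$ and $\delta$ small, the continuation in the proof of Lemma~\ref{l_size} can then be obstructed only at a step $j\ge K$. If $T^jz\notin H_\beta$ and $\delta$ is small, one of the paths $T^{j-1}z(s)$, $T^jz(s)$ stays in $U_{\beta/2}$. By \eqref{gain}, the length of $T^jz(s)$ is then at most $C\delta/(\beta K)$. So in this case we can replace $\Lambda^{-p_j}$ in \eqref{bad} by $\min\big(\Lambda^{-p_j},(\beta K)^{-1}\big)$. The counting in Lemma~\ref{l_size} now bounds the measure of the obstructed points by
\[
\sum_{p\ge0}\mu\big(H_\beta\cap\{\varrho\le C\delta\Lambda^{-p}\}\big)+C\delta\sum_{p\ge0}\min\big(\Lambda^{-p},(\beta K)^{-1}\big).
\]
By \eqref{two}, we can choose $\beta$ so that the first sum is below $\kappa\delta/2$ for small $\delta$. Then choose $K$ so that the second one is below $\kappa\delta/2$.
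\end{proof}

\begin{proof}[Proof of Proposition~\ref{p_inf}]
Let $A\subset V\setminus\Sg^+$ be compact. For $k$ fixed and $z$ near $A$, let $E_k(z)$ be the Lagrangian space of the Jacobi fields which are constant on the leg of $T^kz$. It depends continuously on $z$. The norms of its elements are non-increasing for $t\le t_{k+1}$, so $E_k(z)$ is parametrized by $J(0)$.

Let $J_1,J_2$ be two Jacobi fields with $J_1(0)=J_2(0)=a$, whose norms are non-increasing on $[0,t_k]$. Convexity of $|J_1-J_2|$ gives
\begin{equation}\label{close}
|J_1'(0+)-J_2'(0+)|\le\frac{2|a|}{t_k}\le\frac{2|a|}{kd_0}.
\end{equation}
Hence the tangent spaces to stable graphs near $A$ are within $C/k$ of $E_k$. Also, $E_k$ converges uniformly on $A$ to a Lagrangian space $E_\infty$, whose elements have non-increasing norms.

Fix a unit vector $a\in\R^{n-1}$ and a large $k$. In the coordinates $(y,\eta)$, choose a smooth vector field $e_k=(a,b_k(z))$ near $A$ which is within $1/k$ of $E_k(z)$. Let $V'$ be given by Lemma~\ref{l_tail} with $\kappa=1/k$, and shrink it so that $\bar V'$ lies in the domain of $e_k$. For $z\in V'$ and $\delta$ small, set $z'=z+\delta e_k(z)$. If $z\notin N_{2\delta}$, then by \eqref{close} its stable graph passes within $C\delta/k$ of $z'$. If $z'$ has an unstable graph of radius $C'\delta/k$, with $C'$ large enough, then the two graphs meet by \eqref{cross}. By \eqref{hopf}, $w(z')=w(z)$ for almost all such $z$. Lemmas~\ref{l_tail} and \ref{l_size} therefore give
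\[
\limsup_{\delta\to0}\frac1\delta\int_{V'}|w(z+\delta e_k(z))-w(z)|\,\d\mu\le\frac Ck,
\]
with $C$ independent of $k$. These difference quotients converge to $\langle Dw,e_k\rangle$ as distributions. Thus
\[
\int_A|\omega(e_k,J_z)|\,\sigma(\d z)\le C/k.
\]
Let $k\to\infty$, and let $a$ run over a basis. We see that $J_z$ is $\omega$-orthogonal to $E_\infty(z)$ for $\sigma$-almost every $z\in A$. Since that space is Lagrangian, $J_z\in E_\infty(z)$. The first statement follows by the inner regularity of $\sigma$. The second one follows from the first by the time reversal $(x,v)\mapsto(x,-R_xv)$.
\end{proof}

We can now conclude. For $\sigma$-almost every $z\notin\Sg^+\cup\Sg^-$, the proposition says that $|J_z|$ is constant, which Lemma~\ref{l_conv} forbids. For $\sigma$-almost every $z\in\Sg^-\setminus\Sg^+$, the function $|J_z|$ is non-increasing and has a zero by \eqref{graze}, which is impossible as well. The same applies to $\Sg^+\setminus\Sg^-$. Since $\sigma(\Sg^+\cap\Sg^-)=0$, we get $Dw=0$.

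Thus $w$ is constant on each component of $\M$, and so it assigns a sign to each scatterer. Suppose that both signs occur, and take a shortest segment joining two scatterers of opposite signs. It is normal to both of them and meets no other scatterer. Then $T$ maps an open set on which $w=1$ to one on which $w=-1$, contrary to invariance. Hence $w$ is constant, and Theorem~\ref{thm1} is proved.

\end{document}
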